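\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\allowdisplaybreaks

\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\newcommand{\one}{\mathbf{1}}
\newcommand{\spin}[2]{\langle\sigma_{#1}\sigma_{#2}\rangle}
\newcommand{\dis}[2]{\langle\mu_{#1}\mu_{#2}\rangle}
\newcommand{\even}{\mathcal{E}_{\emptyset}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\El}{\mathsf{E}}
\newcommand{\con}{\leftrightarrow}

\title[The planar Ising model and total positivity in the bulk]{The planar Ising model, electrical networks and total positivity in the bulk}
\author{Claude}
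\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a planar graph carrying a ferromagnetic Ising model in zero field. We construct an explicit positive definite matrix $L$, whose off-diagonal entries are negative on the edges of $G$ and zero elsewhere, such that
\[
\spin av=L^{-1}(a,v)
\]
for every vertex $a$ of the outer face and every vertex $v$ of $G$. It follows that $\det(\spin{a_i}{b_j})$, with the $a_i$ on the outer face and the $b_j$ anywhere, is a sum over systems of disjoint paths, each counted with a positive weight and with the sign of its permutation. This extends the total positivity theorem of Lis from the boundary to the bulk. The construction also gives a bijection between coupling constants and conductances on $G$. From it we obtain a stratification-preserving homeomorphism between the compactified spaces of planar Ising networks and of planar electrical networks, which answers a question of Galashin and Pylyavskyy.
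\end{abstract}

\maketitle

\section{Introduction}

Spins on the boundary of a planar Ising model obey exact relations that fail for spins in general position. The oldest example is the Pfaffian formula of Groeneveld, Boel and Kasteleyn~\cite{GBK}. It was explained in terms of random currents in \cite{Lis,ADTW}, and van Engelenburg, Heeney and Lis~\cite{EHL} recently showed that it essentially characterizes planar Ising models.

Planarity also produces inequalities. A matrix is totally nonnegative if none of its minors is negative. Since the work of Karlin and McGregor~\cite{KM}, the standard source of such matrices has been an expansion of minors over non-intersecting paths. Expansions of this kind were given by Curtis, Ingerman and Morrow~\cite{CIM} for electrical networks, and by Fomin~\cite{Fomin} for Green's functions of random walks. They hold wherever the endpoints of the paths lie, and planarity is only used afterwards, to determine the signs.

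Lis~\cite{Lis} proved that the matrix $(\spin{a_i}{b_j})$ is totally nonnegative when $a_1,\dots,a_k,b_k,\dots,b_1$ lie in this order on the outer face, and that its determinant is positive exactly when disjoint paths join the $a_i$ to the $b_i$. He pointed out the analogy with Fomin's theorem. Galashin and Pylyavskyy~\cite{GP} then identified the closure of the set of all boundary correlation matrices with the totally nonnegative orthogonal Grassmannian. Later developments include an extension to Ashkin--Teller models~\cite{LisAT} and explicit formulas at criticality~\cite{Gal1}. In these total positivity results all the spins lie on one face.

In this article we show that the analogy with random walks comes from an identity. The correlation between a boundary spin and an arbitrary spin is a Green's function for explicit positive weights on the same graph (Theorem~\ref{thm:green}). Hence a path expansion holds for all minors with rows on the boundary and columns anywhere in the graph (Theorem~\ref{thm:minors}). The theorem of Lis quoted above is the case in which the columns lie on the opposite boundary arc. Other cases give total nonnegativity of partial covariances, and nonnegativity of the odd minors of the correlation matrix between two different faces. The expansion can fail as soon as one row leaves the boundary.

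The identity also says something new about the boundary itself. The space studied in \cite{GP} and Lam's compactified space of electrical networks~\cite{Lam} have cell decompositions indexed by the same poset, and \cite[Question~9.2]{GP} asks for a natural homeomorphism between them that preserves the cells. We show that inverting the correlation matrix and adjusting the diagonal gives one (Theorem~\ref{thm:homeo}). A different, algebraic link between the Ising model and minors of symmetric matrices was found by Kenyon and Pemantle~\cite{KP}.

Our starting point is a quadratic identity of Perk~\cite{Perk}, which relates spin correlations to the disorder correlations of Kadanoff and Ceva~\cite{KC}. It involves two edges. We observe that if one of them is on the boundary, then the identity, suitably normalized and summed around a vertex, becomes a linear equation. The positivity results of \cite{Lis,GP} are not used in the proofs of Theorems~\ref{thm:green} and~\ref{thm:minors}.

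Section~\ref{sec:results} states the results. Section~\ref{sec:disorder} proves Perk's identity in the form we need, and Section~\ref{sec:networks} collects facts about electrical networks. The two are combined in Section~\ref{sec:proofs}.

\section{Main results}\label{sec:results}

Let $G=(V,E)$ be a finite connected graph with at least one edge, embedded in the sphere. Multiple edges are allowed and loops are not. We write $e=uv$ if $e$ has endpoints $u$ and $v$. Fix an arbitrary face $o$, draw it as the outer face, and let $W$ be the set of its vertices. For $J:E\to(0,\infty)$, let $\langle\cdot\rangle$ be the expectation for the probability measure on $\{-1,1\}^V$ proportional to $\exp(\sum_{e=uv}J_e\sigma_u\sigma_v)$.

Given faces $f$ and $g$, take a walk from $f$ to $g$ in the dual graph, and let $\gamma$ be the set of edges that it crosses an odd number of times. The disorder correlation is
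\begin{equation}\label{eq:disorder}
\dis fg=\Big\langle\prod_{e=uv\in\gamma}\exp(-2J_e\sigma_u\sigma_v)\Big\rangle .
\end{equation}
It lies in $(0,1]$ and does not depend on the walk (see \eqref{eq:ht}). We put
\[
\psi_a(v)=\spin av,\qquad m_f=\dis of,
\]
and to an edge $e$ with faces $f$ and $g$ on its two sides we assign the weight
\begin{equation}\label{eq:c}
c_e=\frac{\sinh 2J_e}{2\,m_fm_g}.
\end{equation}
Let $C$ be the symmetric $V\times V$ matrix with $C(u,v)=\sum_{e=uv}c_e$, and let $\delta_a$ be the indicator vector of a vertex $a$.

\begin{theorem}\label{thm:green}
For every $v\in V$, the number
\[
d_v=\frac{(C\psi_a)(v)+\delta_a(v)}{\psi_a(v)}
\]
is the same for all $a\in W$. The matrix $L=\diag(d)-C$ is positive definite, and
\[
\spin av=L^{-1}(a,v)\qquad\text{for all } a\in W,\ v\in V.
\]
\end{theorem}

In other words, the Ising model has the same boundary-to-bulk two-point functions as the ferromagnetic Gaussian field on $G$ with covariance $L^{-1}$.

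\begin{example}
Let $G$ be a cycle of length at least three, and let $y=\prod_e\tanh J_e$. The inner face has $m_f=(1-y)/(1+y)$. The inverse of the correlation matrix therefore has the entry $-\frac{1+y}{2(1-y)}\sinh 2J_e$ at an edge $e$, and no other nonzero entries off the diagonal.
\end{example}

Let $A=(a_1,\dots,a_k)$ and $B=(b_1,\dots,b_k)$ be two sequences, each consisting of distinct vertices. They may have vertices in common. Define
\[
M^{A,B}_{i,j}=\spin{a_i}{b_j}.
\]
A \emph{linkage} from $A$ to $B$ is a family $\mathcal P$ of $k$ pairwise vertex-disjoint simple paths, the $i$th of which goes from $a_i$ to $b_{\pi(i)}$ for some permutation $\pi$. A path may consist of a single vertex. We set $\sgn\mathcal P=\sgn\pi$, and write $L_{V\setminus\mathcal P}$ for the principal submatrix of $L$ on the vertices not visited by $\mathcal P$. The empty matrix has determinant $1$.

\begin{theorem}\label{thm:minors}
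If the vertices of $A$ lie in $W$ and those of $B$ are arbitrary, then
\[
\det M^{A,B}=\sum_{\mathcal P}\sgn(\mathcal P)\,\mathrm w(\mathcal P),\qquad
\mathrm w(\mathcal P)=\frac{\det L_{V\setminus\mathcal P}}{\det L}\prod_{e\in\mathcal P}c_e>0,
\]
where the sum is over the linkages from $A$ to $B$. In particular, if no linkage has negative sign, then $\det M^{A,B}\ge0$, with strict inequality if and only if a linkage exists.
\end{theorem}

Here are two situations in which topology fixes the signs. If the boundary of a face visits a vertex several times, the cyclic order refers to any one chosen visit.

\begin{corollary}[Total positivity]\label{cor:tp}
\leavevmode
\begin{enumerate}
\item[(i)] Let $a_1,\dots,a_k,b_k,\dots,b_1$ be distinct vertices in counterclockwise order around $o$, and let $S\subset W$ contain none of them. Then the matrix of partial covariances
\[
M^{A,B}-M^{A,S}(M^{S,S})^{-1}M^{S,B}
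\]
is totally nonnegative. Its minor with rows $A'$ and columns $B'$ is positive if and only if some linkage from $A'$ to $B'$ avoids $S$.
\item[(ii)] Let $a_1,\dots,a_k$ be in counterclockwise order around $o$, and let $b_1,\dots,b_k$ be in counterclockwise order around any other face. Then all minors of $M^{A,B}$ of odd order are nonnegative. Such a minor, with rows $A'$ and columns $B'$, is positive if and only if there is a linkage from $A'$ to $B'$.
\end{enumerate}
\end{corollary}

The case $S=\emptyset$ of (i) is \cite[Corollary~2.2]{Lis}. The parity condition in (ii) is familiar from particles on a circle~\cite{KM}. It cannot be removed, since a cyclic shift of an even number of columns reverses the sign of a determinant. The hypothesis on $A$ in Theorem~\ref{thm:minors} cannot be removed either.

\begin{example}
Let $G=K_{2,3}$, with parts $\{p,q\}$ and $\{w_1,w_2,w_3\}$ and with all couplings equal to $J$. Take $A=(p,w_1,w_2,w_3)$ and $B=(q,w_1,w_2,w_3)$. Three of the four vertices of $A$ lie on a common face, and there is no linkage from $A$ to $B$. Given the spins $\sigma_{w_i}$, the spins $\sigma_p$ and $\sigma_q$ are independent with mean $F=\tanh(J\sum_i\sigma_{w_i})$. Thus $M^{A,B}$ is the Gram matrix of $F,\sigma_{w_1},\sigma_{w_2},\sigma_{w_3}$. These functions are linearly independent because $\tanh3J\ne3\tanh J$, and so $\det M^{A,B}\neq0$.
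\end{example}

Our next result shows that the construction can be reversed. Fix $a\in W$. For an edge $e=uv$ with sides $f$ and $g$, define the conductance
\begin{equation}\label{eq:kappa}
\kappa^{a,o}_e=c_e\,\psi_a(u)\psi_a(v)=\frac{\sinh2J_e}{2}\cdot\frac{\spin au\spin av}{\dis of\dis og}.
\end{equation}

\begin{theorem}\label{thm:bijection}
The map $J\mapsto\kappa^{a,o}$ is a homeomorphism of $(0,\infty)^E$ onto itself. For $b\in W$, the effective resistance between $a$ and $b$ for the conductances $\kappa^{a,o}$ equals $\spin ab^{-2}-1$.
\end{theorem}

We now turn to boundary data. A \emph{circular graph} is a finite graph $H$ embedded in a disk, with $n$ distinct marked vertices $w_1,\dots,w_n$ in cyclic order on the boundary circle. It need not be connected, but we discard components without marked vertices. Couplings $J$ on $H$ define the matrix $M(H,J)=(\spin{w_i}{w_j})$, and $\X_n$ denotes the set of all these matrices as $H$ and $J$ vary.

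Positive conductances $\kappa$ on $H$ define the Laplacian $\Delta_\kappa$, which has off-diagonal entries $-\sum_{e=uv}\kappa_e$ and zero row sums. Its Schur complement onto the marked vertices is the \emph{response matrix}. A \emph{circular pair} of size $k$ is a pair $(A,B)$ of sequences in $\{1,\dots,n\}$ such that $a_1,\dots,a_k,b_k,\dots,b_1$ are distinct and in cyclic order. By \cite{CIM,CGV} (see also \cite[Section~2]{Lam}), a matrix $\Lambda$ is the response matrix of a circular graph if and only if it is symmetric, has zero row sums, and
\begin{equation}\label{eq:cim}
(-1)^k\det\Lambda^{A,B}\ge0\quad\text{for every $k$ and every circular pair of size } k.
\end{equation}
For an invertible matrix $M$ we write
\[
\Lambda(M)=M^{-1}-\diag(M^{-1}\one),
\]
where $\one$ is the vector of ones.

\begin{theorem}\label{thm:boundary}
For every circular graph $H$, the map $M\mapsto\Lambda(M)$ is a bijection from the set of matrices $M(H,J)$ onto the set of response matrices of $H$. Moreover, a symmetric matrix $M$ belongs to $\X_n$ if and only if it is positive definite, has unit diagonal, and satisfies $(-1)^k\det(M^{-1})^{A,B}\ge0$ for every $k$ and every circular pair of size $k$.
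\end{theorem}

\begin{remark}
Let $S$ be the set of marked vertices outside $A$ and $B$, and let $AS$ denote concatenation. Jacobi's formula for the minors of an inverse gives $(-1)^k\det(M^{-1})^{A,B}=\det M^{AS,BS}/\det M$. So the inequalities of Corollary~\ref{cor:tp}(i) characterize $\X_n$ among positive definite matrices with unit diagonal.
\end{remark}

To state the last result we recall the two compactifications. A \emph{cactus graph} is obtained from a circular graph by contracting some edges whose endpoints are both marked, and deleting loops. The $w_i$ may then coincide. We define the $n\times n$ matrix $M(H,J)$ as before, and index the response matrix by the set $N=\{w_1,\dots,w_n\}$. A cactus graph is \emph{reduced} if the strands of its medial graph are not closed, do not cross themselves, and cross each other at most once. The strands then define a perfect matching $\tau$ of $2n$ boundary points, the \emph{medial pairing}, and every perfect matching arises in this way.

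A \emph{grove} is a spanning forest in which every tree contains a marked vertex. It induces a noncrossing partition of $\{1,\dots,n\}$. For such a partition $\lambda$, let $\xi_\lambda$ be the sum of $\prod_{e\in F}\kappa_e$ over the groves $F$ inducing $\lambda$. Let $\xi(H,\kappa)$ be the point of real projective space with coordinates $\xi_\lambda$. We use the following two published results.
\begin{itemize}
\item \cite[Section~6]{GP}: The closure $\overline\X_n$ of $\X_n$ in $\mathbb R^{n\times n}$ is a disjoint union of cells $\X_\tau$. If $H$ is a reduced cactus graph with medial pairing $\tau$, then $\X_\tau$ is the set of all $M(H,J)$.
\item \cite[Section~4]{Lam}: Let $\El_n$ be the closure of the set of points $\xi(H,\kappa)$ with $H$ circular. It consists of the points $\xi(H,\kappa)$ with $H$ a cactus graph. Two cactus networks give the same point if and only if they have the same coincidences among the $w_i$ and the same response matrix. The space $\El_n$ is a disjoint union of cells $\El_\tau$. If $H$ is reduced with medial pairing $\tau$, then $\El_\tau$ is the set of all $\xi(H,\kappa)$.
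\end{itemize}

\begin{theorem}\label{thm:homeo}
The map sending $M\in\X_n$ to the electrical network with response matrix $\Lambda(M)$ extends to a homeomorphism $\overline\X_n\to\El_n$. It maps $\X_\tau$ onto $\El_\tau$ for every $\tau$.
\end{theorem}

\begin{remark}
This homeomorphism involves no choices, and it commutes with rotations and reflections of the labels. We do not claim that it respects planar duality, or that it matches the critical parts of the two spaces, a further property suggested in \cite{Gal2}.
\end{remark}

\section{Order and disorder correlations}\label{sec:disorder}

Write
\[
x_e=\tanh J_e,\qquad t_e=\tfrac12\sinh2J_e=\frac{x_e}{1-x_e^2}.
\]
For $\eta\subseteq E$, let $x^\eta=\prod_{e\in\eta}x_e$, let $\eta_e$ be the indicator of $e\in\eta$, and let $\partial\eta$ be the set of vertices of odd degree in $\eta$. We call $\eta$ \emph{even} if $\partial\eta=\emptyset$. An even set determines signs $\chi_f(\eta)$ on the faces, with $\chi_o(\eta)=1$, which change exactly across the edges of $\eta$. They satisfy $\chi_f(\eta\triangle\eta')=\chi_f(\eta)\chi_f(\eta')$.

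The insertion in \eqref{eq:disorder} reverses the couplings on $\gamma$. With $Z=\sum_{\partial\eta=\emptyset}x^\eta$, the high-temperature expansion therefore gives
\begin{equation}\label{eq:ht}
\spin uv=\frac1Z\sum_{\partial\eta=\{u\}\triangle\{v\}}x^\eta,\qquad
\dis fg=\frac1Z\sum_{\partial\eta=\emptyset}x^\eta\chi_f(\eta)\chi_g(\eta).
\end{equation}
In particular $\spin uv>0$. If $e=uv$ has sides $f$ and $g$, then
\begin{gather}
\dis fg=\cosh2J_e-\spin uv\sinh2J_e,\label{eq:adjacent}\\
\psi_a(v)\ge x_e\psi_a(u),\qquad m_g\ge \exp(-2J_e)\,m_f.\label{eq:harnack}
\end{gather}
Indeed, \eqref{eq:adjacent} is \eqref{eq:disorder} with $\gamma=\{e\}$. The first inequality follows from the bijection $\eta\mapsto\eta\triangle\{e\}$ in \eqref{eq:ht}, and the second from replacing $\gamma$ by $\gamma\triangle\{e\}$ in \eqref{eq:disorder}.

To multiply two correlations we use the weights of the double random current from \cite[Theorem~3.2]{Lis}. Let $\omega=(\omega_1,\omega_2)$ be a pair of disjoint sets of edges, and write $\omega$ also for their union. Let $\even(\omega)$ be the group of even subsets of $\omega$, and set
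\[
\rho(\omega)=|\even(\omega)|\prod_{e\in\omega_1}x_e\prod_{e\in\omega_2}x_e^2\prod_{e\notin\omega}(1-x_e^2).
\]

\begin{lemma}\label{lem:double}
For every function $\Phi$ of two sets of edges,
\[
\sum_{\eta,\eta'\subseteq E}x^\eta x^{\eta'}\Phi(\eta,\eta')
=\sum_\omega\frac{\rho(\omega)}{|\even(\omega)|}\sum_{\eta\subseteq\omega}\Phi(\eta,\eta\triangle\omega_1).
\]
\end{lemma}

\begin{proof}
The term $\Phi(\eta,\eta')$ appears on the right when $\omega_1=\eta\triangle\eta'$ and $\omega_2$ is the union of $\eta\cap\eta'$ with any subset of $E\setminus(\eta\cup\eta')$. In the sum over this subset each edge contributes $x_e^2+(1-x_e^2)=1$. What remains is $x^\eta x^{\eta'}$.
\end{proof}

Let $e$ be an edge oriented from $u$ to $v$, with the face $f$ on its left and $g$ on its right. Let $e'$ be an oriented edge with corresponding data $u',v',f',g'$. Define
\begin{align*}
Q(e,e')&=\spin u{u'}\spin v{v'}-\spin u{v'}\spin v{u'},\\
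Q^*(e,e')&=\dis f{f'}\dis g{g'}-\dis f{g'}\dis g{f'}.
\end{align*}
Let $\varepsilon(e,e')$ be $1$ if $e'=e$, $-1$ if $e'$ is the reversal of $e$, and $0$ otherwise.

For distinct edges the following is the identity of Perk~\cite{Perk}. We give a proof because we need its exact sign, and we need it when vertices, faces or edges coincide.

\begin{theorem}\label{thm:perk}
For all oriented edges $e$ and $e'$,
\[
4t_et_{e'}\,Q(e,e')+Q^*(e,e')=4t_e\spin uv\dis fg\,\varepsilon(e,e').
\]
\end{theorem}

\begin{proof}
Suppose first that $e'=e$, and write $y=\spin uv$. By \eqref{eq:adjacent}, the left side is
\[
(1-y^2)\sinh^22J_e+1-(\cosh2J_e-y\sinh2J_e)^2 .
\]
This equals $2y\sinh2J_e\,(\cosh2J_e-y\sinh2J_e)$, which is the right side. Reversing $e'$ changes the sign of both sides. From now on we may therefore assume that $e$ and $e'$ are different as unoriented edges.

\emph{The spin term.} Write $\con$ for connectivity in the graph $(V,\omega)$. The number of $\eta\subseteq\omega$ with $\partial\eta=\{u\}\triangle\{u'\}$ is $|\even(\omega)|$ if $u\con u'$, and zero otherwise. By \eqref{eq:ht} and Lemma~\ref{lem:double},
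\[
Z^2Q(e,e')=\sum_\omega\rho(\omega)\big(1_{\{u\con u'\}}-1_{\{u\con v'\}}\big),
\]
where the sum is over $\omega$ with $\partial\omega_1=\{u\}\triangle\{v\}\triangle\{u'\}\triangle\{v'\}$. Every component of such an $\omega$ contains an even number of entries of the list $u,v,u',v'$. If $u\con v$, then $u'\con v'$ and the summand vanishes.

Let $\mathcal A$ be the set of the remaining $\omega$. For $\omega\in\mathcal A$, the components $K\ni u$ and $K'\ni v$ are distinct, and each contains exactly one of $u',v'$. Both $e$ and $e'$ join $K$ to $K'$, so neither belongs to $\omega$. Put $s(\omega)=1$ if $u'\in K$, and $s(\omega)=-1$ if $v'\in K$. Then
\begin{equation}\label{eq:Q}
Z^2Q(e,e')=\sum_{\omega\in\mathcal A}\rho(\omega)s(\omega).
\end{equation}

\emph{The disorder term.} For even $\eta,\eta'$, abbreviate $\chi=\chi(\eta)$ and $\chi'=\chi(\eta')$. Symmetrizing in $\eta$ and $\eta'$, we get from \eqref{eq:ht} that
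\[
Z^2Q^*(e,e')=\frac12\sum_{\eta,\eta'\text{ even}}x^\eta x^{\eta'}
(\chi_f\chi'_g-\chi_g\chi'_f)(\chi_{f'}\chi'_{g'}-\chi_{g'}\chi'_{f'}).
\]
Since $\chi_g=(1-2\eta_e)\chi_f$, the first bracket is $2\chi_f(\eta\triangle\eta')(\eta_e-\eta'_e)$, and similarly for the second. Apply Lemma~\ref{lem:double}. The product $(\eta_e-\eta'_e)(\eta_{e'}-\eta'_{e'})$ vanishes unless $e,e'\in\eta\triangle\eta'$, and in that case it equals $(-1)^{\eta_e+\eta_{e'}}$. This is a character of the group of even subsets, so it sums to zero unless it is trivial. Hence
\begin{equation}\label{eq:Qstar}
Z^2Q^*(e,e')=2\sum_{\hat\omega\in\mathcal B}\rho(\hat\omega)\,\chi_f(\hat\omega_1)\chi_{f'}(\hat\omega_1),
\end{equation}
where $\mathcal B$ is the set of $\hat\omega$ such that $\hat\omega_1$ is even and contains $e$ and $e'$, and every even subset of $\hat\omega$ contains both or neither of $e,e'$.

\emph{Comparison of weights.} The map $\omega\mapsto\hat\omega=(\omega_1\cup\{e,e'\},\omega_2)$ is a bijection from $\mathcal A$ to $\mathcal B$. Indeed, if $\omega\in\mathcal A$, then $e$ and $e'$ are the only edges of $\hat\omega$ leaving $K$, and an even set has an even number of edges leaving $K$. Conversely, if $\hat\omega\in\mathcal B$, then $\hat\omega\setminus\{e,e'\}$ has no path from $u$ to $v$, since together with $e$ it would form a cycle avoiding $e'$.

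Adding $e$ to $\omega$ merges two components, and then adding $e'$ closes a cycle. Thus $|\even(\hat\omega)|=2|\even(\omega)|$ and $\rho(\hat\omega)=2t_et_{e'}\rho(\omega)$. In view of \eqref{eq:Q} and \eqref{eq:Qstar}, it remains to prove that
\begin{equation}\label{eq:sign}
\chi_f(\hat\omega_1)\chi_{f'}(\hat\omega_1)=-s(\omega).
\end{equation}

\emph{Comparison of signs.} The function $\chi_f\chi_{f'}$ is multiplicative under symmetric difference. On a simple cycle it equals $-1$ exactly when the cycle separates $f$ from $f'$. Let $\Gamma$ be a simple cycle formed by $e$, a path in $K'$, the edge $e'$, and a path in $K$. Then $\hat\omega_1\triangle\Gamma$ is an even subset of $\omega$, and so it is an edge-disjoint union of simple cycles of $\omega$. Each of these cycles is disjoint from one of $K,K'$. That component, together with the interiors of $e$ and $e'$, connects $f$ to $f'$ in the complement of the cycle. So none of these cycles separates $f$ from $f'$, and we may replace $\hat\omega_1$ by $\Gamma$ in \eqref{eq:sign}.

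Orient $\Gamma$ along $e$, so that $f$ is on its left. If $s(\omega)=1$, then $\Gamma$ traverses $e'$ from $v'$ to $u'$, and $f'$ is on its right. If $s(\omega)=-1$, then $\Gamma$ traverses $e'$ from $u'$ to $v'$, and $f'$ is on its left. This proves \eqref{eq:sign}.
\end{proof}

\section{Electrical networks}\label{sec:networks}

This section does not involve the Ising model. Consider a finite graph with positive edge weights $c$, and a symmetric matrix $T$ indexed by its vertices with off-diagonal entries $T(u,v)=-\sum_{e=uv}c_e$. For a positive function $\varphi$ on the vertices we have the ground state transformation
\begin{equation}\label{eq:ground}
\diag(\varphi)\,T\diag(\varphi)=\Delta_\kappa+\diag(\varphi\cdot T\varphi),\qquad \kappa_e=c_e\varphi(u)\varphi(v)\ \text{ for } e=uv,
\end{equation}
where the dot denotes the pointwise product. Indeed, the two sides have the same off-diagonal entries and the same row sums.

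We call $T$ \emph{admissible} if it is also positive definite. The next lemma is classical. Its second part is a determinantal form of the path expansions in \cite{CIM,Fomin}.

\begin{lemma}\label{lem:paths}
Let $T$ be admissible.
\begin{enumerate}
\item[(i)] $T^{-1}(u,v)$ is positive if $u$ and $v$ are in the same component, and zero otherwise.
\item[(ii)] For any two sequences $A$, $B$ of $k$ distinct vertices,
\[
\det\big(T^{-1}(a_i,b_j)\big)=\sum_{\mathcal P}\sgn(\mathcal P)\frac{\det T_{V\setminus\mathcal P}}{\det T}\prod_{e\in\mathcal P}c_e,
\]
where the sum is over the linkages from $A$ to $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), multiply $T$ on both sides by a positive diagonal matrix to bring it to the form $I-Y$, where $Y$ is entrywise nonnegative. The largest eigenvalue of $Y$ is less than $1$, and by the Perron--Frobenius theorem so is its spectral radius. The claim follows from $(I-Y)^{-1}=\sum_jY^j$.

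For (ii), let $U=(T^{-1}(a_i,b_j))$ and let $z_1,\dots,z_k$ be variables. Sylvester's determinant identity gives
\[
\det\Big(T-\sum_iz_i\delta_{b_i}\delta_{a_i}^{\top}\Big)=\det T\cdot\det\big(I-\diag(z)U\big).
\]
The coefficient of $z_1\cdots z_k$ on the right is $(-1)^k\det T\det U$.

Form a directed graph with both orientations of each edge $e$, of weight $c_e$, and with extra arcs $b_i\to a_i$ of weight $z_i$. The left side is a sum over families of vertex-disjoint directed cycles. Each cycle contributes minus the product of its weights, and each uncovered vertex $v$ contributes $T(v,v)$. In a family using all the extra arcs, the cycles through these arcs are obtained by closing up a unique linkage $\mathcal P$. Their number is the number of cycles of its permutation, so they contribute the sign $(-1)^k\sgn\mathcal P$. The sum over the rest of the family is $\det T_{V\setminus\mathcal P}$. Comparing coefficients proves (ii).
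\end{proof}

The next lemma normalizes a network so that its marked vertices have unit variance. The variational argument is the usual one from covariance selection~\cite{Dempster}.

\begin{lemma}\label{lem:normalize}
Let $\Lambda$ be a response matrix indexed by $N$. There is a diagonal matrix $D$ such that $\Lambda+D$ is positive definite and $(\Lambda+D)^{-1}$ has unit diagonal. The diagonal entries of any such $D$ lie in $[-|N|,1]$.
\end{lemma}

\begin{proof}
On positive definite matrices, the function $\tr K-\log\det K$ is the sum of $s-\log s$ over the eigenvalues $s$ of $K$, so its sublevel sets are compact. It therefore attains a minimum on the nonempty, relatively closed set where $K-\Lambda$ is diagonal. At the minimum, the derivative in $K(v,v)$ is $1-K^{-1}(v,v)=0$.

Now let $D$ be as in the statement and put $U=(\Lambda+D)^{-1}$. The entries of $U$ are at most $1$, and $\Lambda$ has zero row sums and nonpositive off-diagonal entries. The diagonal of $(\Lambda+D)U=I$ gives
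\[
1=D(v,v)+\sum_{w\ne v}|\Lambda(v,w)|\big(1-U(w,v)\big)\ge D(v,v).
\]
Also $\tr D=\one^\top(\Lambda+D)\one>0$, which gives the lower bound.
\end{proof}

Response matrices may diverge along a convergent sequence in $\El_n$, so we work with a resolvent instead. Let $(H,\kappa)$ be a cactus network with response matrix $\Lambda$. Let $P$ be the matrix with rows indexed by $\{1,\dots,n\}$, columns indexed by $N$, and entries $P(i,v)=1_{\{w_i=v\}}$. Then $P^\top P$ is diagonal, and its entry $q_v$ is the number of $i$ with $w_i=v$. Define the symmetric $n\times n$ matrix
\[
R=P(\Lambda+P^\top P)^{-1}P^\top .
\]

\begin{lemma}\label{lem:resolvent}
The matrix $R$ depends only on $\xi=\xi(H,\kappa)$, and it is a continuous function of $\xi\in\El_n$. If $D$ is as in Lemma~\ref{lem:normalize} and $M=P(\Lambda+D)^{-1}P^\top$, then
\begin{equation}\label{eq:resolvent}
M=R+RXM
\end{equation}
for a diagonal matrix $X$ with entries in $[0,n+1]$.
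\end{lemma}

\begin{proof}
Put $q_v=0$ for unmarked $v$. Then $R_{i,j}=(\Delta_\kappa+\diag q)^{-1}(w_i,w_j)$. Apply the all minors matrix-tree theorem~\cite{Chaiken} to $H$ with an additional root, joined to each $v$ by conductance $q_v$. It says that $\det(\Delta_\kappa+\diag q)$ is the sum over spanning forests $F$ of $H$ of $\prod_{e\in F}\kappa_e$, multiplied by the total of $q$ on each tree. The $(u,v)$ cofactor is the same sum over the forests connecting $u$ to $v$, with the factor of the tree containing $u$ omitted. For marked $u$ only groves contribute to either sum, and so
\[
R_{i,j}=\frac{\sum_{\lambda:\ i\sim_\lambda j}\ \xi_\lambda\prod_{\beta\in\lambda,\ i\notin\beta}|\beta|}{\sum_\lambda\xi_\lambda\prod_{\beta\in\lambda}|\beta|}.
\]
Here $\beta$ runs over blocks, and $i\sim_\lambda j$ means that $i$ and $j$ are in the same block. Points of $\El_n$ have nonnegative homogeneous coordinates, so the denominator does not vanish on $\El_n$. This proves the first claim.

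Set $X_{i,i}=1-D(w_i,w_i)/q_{w_i}$, which lies in $[0,n+1]$ by Lemma~\ref{lem:normalize}. Then $P^\top XP=P^\top P-D$, and hence
\[
(\Lambda+D)^{-1}-(\Lambda+P^\top P)^{-1}=(\Lambda+P^\top P)^{-1}P^\top XP(\Lambda+D)^{-1}.
\]
Multiplying by $P$ on the left and $P^\top$ on the right gives \eqref{eq:resolvent}.
\end{proof}

\begin{lemma}\label{lem:unique}
Let $R$ be symmetric. There is at most one symmetric positive semidefinite matrix $M$ with unit diagonal that satisfies \eqref{eq:resolvent} for some diagonal $X$.
\end{lemma}

\begin{proof}
Let $(M,X)$ and $(M',X')$ be two solutions. We have $M=R(I+XM)$ and, after transposing, $M'=(I+M'X')R$. Therefore $M'(I+XM)=(I+M'X')M$, that is,
\[
M'-M=M'YM,\qquad Y=X'-X.
\]
Since $Y$ is diagonal and $M'-M$ has zero diagonal, $\tr(YM'YM)=0$. This trace is the sum of the squares of the entries of $(M')^{1/2}YM^{1/2}$. Hence $M'YM=0$ and $M'=M$.
\end{proof}

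\section{Proofs of main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:green}]
Let $e'$ be an edge on the boundary of $o$, oriented from $a$ to $a'$ so that $o$ is on its left. Let $h$ be the face on its right, possibly equal to $o$, and put
\[
r_f=\frac{\dis hf}{m_f}
\]
for every face $f$. Let $e$ be any edge, oriented from $v$ to $w$, with $f$ on its left and $g$ on its right. Then $Q^*(e,e')=m_fm_g(r_g-r_f)$. If $\varepsilon(e,e')\ne0$, then $\dis fg=m_h=m_fm_g$, because $m_o=1$. Dividing the identity of Theorem~\ref{thm:perk} by $m_fm_g$, we obtain
\begin{equation}\label{eq:key}
4t_{e'}c_e\big(\psi_a(v)\psi_{a'}(w)-\psi_{a'}(v)\psi_a(w)\big)+r_g-r_f=4t_{e'}\psi_a(a')\,\varepsilon(e,e').
\end{equation}

Fix $v$ and sum \eqref{eq:key} over the edges oriented away from $v$. Each corner at $v$ is to the left of one such edge and to the right of one, so the terms $r_g-r_f$ cancel. The sum of $\varepsilon(e,e')$ is $\delta_a(v)-\delta_{a'}(v)$. Thus
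\begin{align*}
\psi_a(v)(C\psi_{a'})(v)-\psi_{a'}(v)(C\psi_a)(v)&=\psi_a(a')\big(\delta_a(v)-\delta_{a'}(v)\big)\\
&=\psi_{a'}(v)\delta_a(v)-\psi_a(v)\delta_{a'}(v).
\end{align*}
Dividing by $\psi_a(v)\psi_{a'}(v)$ shows that $a$ and $a'$ give the same value of $d_v$. Since $G$ is connected, so is the boundary of $o$, and hence all $a\in W$ give the same value.

By the definition of $d$, we have $L\psi_a=\delta_a$ for every $a\in W$. Since $\psi_a(a)=1$, equation \eqref{eq:ground} gives
\begin{equation}\label{eq:gauge}
\diag(\psi_a)\,L\diag(\psi_a)=\Delta_{\kappa^{a,o}}+\delta_a\delta_a^\top .
\end{equation}
The right side is positive definite because $G$ is connected. So $L$ is positive definite and $\psi_a=L^{-1}\delta_a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minors}]
By Theorem~\ref{thm:green}, the matrix $L$ is admissible and $M^{A,B}_{i,j}=L^{-1}(a_i,b_j)$. Apply Lemma~\ref{lem:paths}(ii). The weights are positive because all principal minors of $L$ are positive.
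\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tp}]
The hypotheses pass to subsequences of $A$ and $B$, so it suffices to consider the full determinants.

In (i), the determinant equals $\det M^{AS,BS}/\det M^{S,S}$. The denominator is a principal minor of $L^{-1}$, so it is positive. In a linkage from $AS$ to $BS$, the path starting at $s\in S$ and the path ending at $s$ share a vertex. They are therefore the same path, which consists of $s$ alone. The other paths form a linkage from $A$ to $B$ avoiding $S$, and by the Jordan curve theorem they join $a_i$ to $b_i$ for each $i$. So every linkage has positive sign, and Theorem~\ref{thm:minors} applies.

In (ii), remove a small disk from each of the two faces of the sphere to obtain an annulus. Join the $a_i$ to one boundary circle and the $b_i$ to the other by disjoint arcs inside the respective faces. A linkage then extends to $k$ disjoint crossings of the annulus. These meet the two circles in the same cyclic order, so the permutation is a power of a $k$-cycle. It is even when $k$ is odd, and Theorem~\ref{thm:minors} applies again.
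\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bijection}]
Write $\kappa=\kappa^{a,o}$ and $U=(\Delta_\kappa+\delta_a\delta_a^\top)^{-1}$. By \eqref{eq:gauge} and Theorem~\ref{thm:green},
\begin{equation}\label{eq:U}
U(b,v)=\frac{\psi_b(v)}{\psi_a(b)\psi_a(v)}\qquad\text{for } b\in W,\ v\in V.
\end{equation}
In particular $U(b,b)=\spin ab^{-2}$. On the other hand, $U$ is the Green's function of the network in which $a$ is grounded through a unit resistor. So $U(b,b)$ is one plus the effective resistance between $a$ and $b$. This proves the second statement.

\emph{Injectivity.} We recover $J$ from $\kappa$ by moving the pair $(a,o)$ through the graph. By \eqref{eq:U}, for each $b\in W$ the conductances $\kappa$ determine the number $\psi_a(b)$ and the function $p_b=\psi_b/\psi_a$. Hence they determine
\[
\kappa^{b,o}_e=\kappa_e\,p_b(u)p_b(v),\qquad e=uv.
\]
Now take any edge $e'$ on the boundary of $o$, oriented with $o$ on its left, and let $h$ be the face on its right. By what we have just shown, we may assume that its initial vertex is $a$. Call its other endpoint $a'$. We have $\kappa_{e'}=t_{e'}\psi_a(a')/m_h$, so \eqref{eq:adjacent} gives
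\[
\coth2J_{e'}=\psi_a(a')\Big(1+\frac1{2\kappa_{e'}}\Big).
\]
Thus $\kappa$ determines $J_{e'}$, and by \eqref{eq:adjacent} also $r_o=m_h$. Equation \eqref{eq:key} can be written as
\[
r_g-r_f=4t_{e'}\Big(\psi_a(a')\varepsilon(e,e')-\kappa_e\big(p_{a'}(w)-p_{a'}(v)\big)\Big).
\]
Its right side is now known, so $r$ is determined on all faces. This determines $\kappa^{a,h}_e=\kappa_e/(r_fr_g)$ for every edge $e$ with sides $f,g$. We can then repeat the argument with $h$ as the distinguished face. Since the dual graph is connected, we recover every coupling constant.

\emph{Properness.} Let $J$ range over the preimage of a compact subset of $(0,\infty)^E$. Call a vertex $v$ \emph{good} if $\psi_a(v)$ is bounded away from zero on this preimage, and call a face $f$ good if the same holds for $m_f$. Then $a$ and $o$ are good. Suppose that an edge $e=uv$ with sides $f,g$ has a good endpoint $u$ and a good side $f$. All correlations are at most $1$, so \eqref{eq:harnack} gives
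\[
t_ex_e\,\psi_a(u)^2\le\kappa_e\le\frac{t_e\exp(2J_e)}{m_f^2}.
\]
The first inequality bounds $J_e$ from above, and the second bounds it away from zero. By \eqref{eq:harnack} again, $v$ and $g$ are good. The next edge around either endpoint of $e$ shares a vertex and a face with $e$, so the same argument applies to it. Starting from an edge at $a$ that borders $o$, we reach all edges, because $G$ is connected. Hence $J$ stays in a compact subset of $(0,\infty)^E$.

The map $J\mapsto\kappa$ is continuous and injective, so it is open by invariance of domain. It is proper, so its image is closed. Since $(0,\infty)^E$ is connected, the map is onto, and it is a homeomorphism.
\end{proof}

One more lemma is needed for the last two theorems. Let $H$ be a cactus graph, and let $M_N=(\spin uv)_{u,v\in N}$ for couplings $J$ on $H$. This is the Gram matrix of linearly independent functions, so it is positive definite. Note that $M(H,J)=PM_NP^\top$. We say that $J$ \emph{matches} conductances $\kappa$ on $H$ if their response matrix $\Lambda$ differs from $M_N^{-1}$ by a diagonal matrix. Equivalently, $\Lambda=\Lambda(M_N)$.

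\begin{lemma}\label{lem:match}
On any cactus graph, every $J$ matches some $\kappa$, and every $\kappa$ is matched by some $J$.
\end{lemma}

\begin{proof}
Both $M_N$ and $\Lambda$ are block diagonal with respect to the components of $H$, and the claim is trivial for an isolated vertex. We may therefore assume that $H$ is connected and has an edge. The set $N$ lies on its outer face, so Theorems~\ref{thm:green} and~\ref{thm:bijection} apply with $G=H$ and $N\subseteq W$.

Given $J$, let $\varphi$ be the function equal to $1$ on $N$ and satisfying $L\varphi=0$ off $N$. Its restriction to $V\setminus N$ is $(L_{V\setminus N})^{-1}y$, where $y(v)=\sum_{w\in N}C(v,w)$. Every component of $H-N$ is adjacent to $N$, so $\varphi>0$ by Lemma~\ref{lem:paths}(i). By \eqref{eq:ground},
\[
\diag(\varphi)\,L\diag(\varphi)=\Delta_\kappa+D
\]
for positive conductances $\kappa$ and a diagonal matrix $D$ supported on $N$. Invert both sides and restrict to $N$. The left side gives $M_N$ by Theorem~\ref{thm:green}, and the right side gives $(\Lambda+D)^{-1}$. So $J$ matches $\kappa$.

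Conversely, given $\kappa$, take $D$ from Lemma~\ref{lem:normalize}, extend it by zero, and put $T=\Delta_\kappa+D$. Both $T_{V\setminus N}$ and the Schur complement $\Lambda+D$ are positive definite, so $T$ is admissible. The restriction of $T^{-1}$ to $N$ is $(\Lambda+D)^{-1}$, which has unit diagonal. Fix $a\in N$ and let $\varphi=T^{-1}\delta_a$. Then $\varphi(a)=1$, and $\varphi>0$ by Lemma~\ref{lem:paths}(i). By \eqref{eq:ground},
\[
\diag(\varphi)\,T\diag(\varphi)=\Delta_{\kappa'}+\delta_a\delta_a^\top
\]
for some positive conductances $\kappa'$. Theorem~\ref{thm:bijection} provides $J$ with $\kappa^{a,o}=\kappa'$. Comparing with \eqref{eq:gauge}, we find
\[
\frac{L^{-1}(u,v)}{\psi_a(u)\psi_a(v)}=\frac{T^{-1}(u,v)}{\varphi(u)\varphi(v)}\qquad\text{for all } u,v\in V.
\]
For $u=v\in N$ both numerators equal $1$, so $\psi_a=\varphi$ on $N$. Hence $M_N=(\Lambda+D)^{-1}$, and $J$ matches $\kappa$.
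\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boundary}]
For a circular graph $P=I$. By Lemma~\ref{lem:match}, the map $M\mapsto\Lambda(M)$ sends the matrices $M(H,J)$ onto the response matrices of $H$. By Lemmas~\ref{lem:resolvent} and~\ref{lem:unique}, for a given response matrix $\Lambda$ there is only one positive definite $M$ with unit diagonal and $\Lambda(M)=\Lambda$. In particular the map is injective.

The minors in \eqref{eq:cim} involve no diagonal entries, so they are the same for $M^{-1}$ and $\Lambda(M)$. Hence every $M\in\X_n$ satisfies the stated conditions. Conversely, if $M$ satisfies them, then $\Lambda(M)$ is the response matrix of some circular graph $H$, by the characterization \eqref{eq:cim}. So $\Lambda(M)=\Lambda(M(H,J))$ for some $J$, and the uniqueness above gives $M=M(H,J)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homeo}]
We construct the inverse map $\Theta:\El_n\to\overline\X_n$. Given $\xi=\xi(H,\kappa)$, use Lemma~\ref{lem:match} to choose $J$ matching $\kappa$, and set $\Theta(\xi)=M(H,J)$. This matrix lies in $\overline\X_n$, since contracting an edge is the limit in which its coupling tends to infinity. It is positive semidefinite with unit diagonal, and by Lemma~\ref{lem:resolvent} it satisfies \eqref{eq:resolvent} with $R=R(\xi)$. By Lemma~\ref{lem:unique}, it does not depend on the choice of $H$, $\kappa$ or $J$.

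By Lemma~\ref{lem:match}, for every cactus graph $H$ the map $\Theta$ sends the set of all $\xi(H,\kappa)$ onto the set of all $M(H,J)$. Taking $H$ reduced, we get $\Theta(\El_\tau)=\X_\tau$ for every $\tau$. In particular $\Theta$ is onto.

Every spin configuration on $H$ has positive probability, so $M(H,J)_{i,j}=1$ if and only if $w_i=w_j$. Thus $\Theta(\xi)$ determines the coincidences among the marked vertices. It also determines $M_N$, and hence the response matrix $\Lambda(M_N)$. These data determine $\xi$, so $\Theta$ is injective.

To prove continuity, let $\xi_j\to\xi$ and $M_j=\Theta(\xi_j)$. By Lemma~\ref{lem:resolvent},
\[
M_j=R(\xi_j)+R(\xi_j)X_jM_j,
\]
where the diagonal matrices $X_j$ are bounded and $R(\xi_j)\to R(\xi)$. The $M_j$ are bounded as well. Any subsequential limit $(M,X)$ of $(M_j,X_j)$ satisfies \eqref{eq:resolvent} with $R=R(\xi)$, and $M$ is positive semidefinite with unit diagonal. By Lemma~\ref{lem:unique}, $M=\Theta(\xi)$. Hence $M_j\to\Theta(\xi)$.

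Since $\El_n$ is compact, the continuous bijection $\Theta$ is a homeomorphism. By construction, its inverse sends $M\in\X_n$ to the network with response matrix $\Lambda(M)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADTW} M. Aizenman, H. Duminil-Copin, V. Tassion and S. Warzel, \emph{Emergent planarity in two-dimensional Ising models with finite-range interactions}, Invent. Math. \textbf{216} (2019).

\bibitem{Chaiken} S. Chaiken, \emph{A combinatorial proof of the all minors matrix tree theorem}, SIAM J. Algebraic Discrete Methods \textbf{3} (1982).

\bibitem{CGV} Y. Colin de Verdi\`ere, I. Gitler and D. Vertigan, \emph{R\'eseaux \'electriques planaires II}, Comment. Math. Helv. \textbf{71} (1996).

\bibitem{CIM} E. B. Curtis, D. Ingerman and J. A. Morrow, \emph{Circular planar graphs and resistor networks}, Linear Algebra Appl. \textbf{283} (1998).

\bibitem{Dempster} A. P. Dempster, \emph{Covariance selection}, Biometrics \textbf{28} (1972).

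\bibitem{EHL} D. van Engelenburg, L. Heeney and M. Lis, \emph{Double cluster swapping for spin models: Pfaffian relations and sharpness}, arXiv:2609.01362.

\bibitem{Fomin} S. Fomin, \emph{Loop-erased walks and total positivity}, Trans. Amer. Math. Soc. \textbf{353} (2001).

\bibitem{Gal1} P. Galashin, \emph{A formula for boundary correlations of the critical Ising model}, arXiv:2010.13345.

\bibitem{Gal2} P. Galashin, \emph{Critical varieties in the Grassmannian}, arXiv:2102.13339.

\bibitem{GP} P. Galashin and P. Pylyavskyy, \emph{Ising model and the positive orthogonal Grassmannian}, Duke Math. J. \textbf{169} (2020); arXiv:1807.03282.

\bibitem{GBK} J. Groeneveld, R. J. Boel and P. W. Kasteleyn, \emph{Correlation-function identities for general planar Ising systems}, Physica A \textbf{93} (1978).

\bibitem{KC} L. P. Kadanoff and H. Ceva, \emph{Determination of an operator algebra for the two-dimensional Ising model}, Phys. Rev. B \textbf{3} (1971).

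\bibitem{KM} S. Karlin and J. McGregor, \emph{Coincidence probabilities}, Pacific J. Math. \textbf{9} (1959).

\bibitem{KP} R. Kenyon and R. Pemantle, \emph{Principal minors and rhombus tilings}, J. Phys. A \textbf{47} (2014).

\bibitem{Lam} T. Lam, \emph{Electroid varieties and a compactification of the space of electrical networks}, Adv. Math. \textbf{338} (2018); arXiv:1402.6261.

\bibitem{Lis} M. Lis, \emph{The planar Ising model and total positivity}, J. Stat. Phys. \textbf{166} (2017); arXiv:1606.06068.

\bibitem{LisAT} M. Lis, \emph{On boundary correlations in planar Ashkin--Teller models}, Int. Math. Res. Not. (2022); arXiv:2009.12131.

\bibitem{Perk} J. H. H. Perk, \emph{Quadratic identities for Ising model correlations}, Phys. Lett. A \textbf{79} (1980).

\end{thebibliography}

\end{document}
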